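\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{indentfirst}
\usepackage[colorlinks=true]{hyperref}
\usepackage[a4paper,text={160true mm,230true mm},centering]{geometry}

\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}

\def\ZZ{{\mathbb Z}}
\def\RR{{\mathbb R}}
\def\EE{{\mathbb E}}
\def\PP{{\mathbb P}}
\def\cB{{\mathcal B}}
\def\cL{{\mathcal L}}
\def\cN{{\mathcal N}}

\begin{document}

\title{The Bernoulli property of permutive cellular automata\\ and a zero--one law}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every cellular automaton on $\ZZ^d$ which is permutive at a nonzero vertex of its neighborhood, such as Rule~30, has a Bernoulli natural extension. This follows from a general zero--one law: a weakly mixing system is Bernoulli as soon as the very weak Bernoulli matching succeeds on a fixed positive proportion of times for arbitrarily fine partitions.
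\end{abstract}

\tableofcontents

\section{Introduction}

Surjective cellular automata preserve the uniform measure \cite{Hed69}, so one can ask how random they are as measure-preserving systems. The strongest answer is that the natural extension is isomorphic to a Bernoulli shift. This holds for all ergodic linear automata, as a special case of the theory of compact group automorphisms \cite{Lin77}; see also \cite{ChC15}.

Among nonlinear automata, the permutive ones have been studied the most. Their mixing properties were obtained by Willson \cite{Wil75}, Shirvani and Rogers \cite{ShR91}, Kleveland \cite{Kle97} and Chang \cite{Cha14}. In dimension one, the Bernoulli property is known for permutive rules whose neighborhood lies on one side of the origin, and for rules which are permutive at both ends \cite{She92,Kle97}. For a general rule which is permutive at one end, away from the origin, Shereshevsky \cite{She97} proved the K-property. We refer to Pivato \cite{Piv09} for a survey, which also asks for results on non-permutive and multidimensional automata.

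Since K-automorphisms need not be Bernoulli \cite{Orn73}, these works left open whether permutivity at one end implies the Bernoulli property. The best known test case is Wolfram's Rule~30,
$$F(x)_i=x_{i-1}+x_i+x_{i+1}+x_ix_{i+1}\pmod 2,$$
which was proposed as a random sequence generator in \cite{Wol86}. Under the uniform measure, the successive states of a single cell are independent. This describes only one factor of the system, and to our knowledge the Bernoulli property of Rule~30 was not known. In this paper we settle the question in all dimensions.

Let $(A,p)$ be a standard probability space, the main example being a finite set with the uniform measure, and let $\mu_0=p^{\otimes\ZZ^d}$. A finite set $\cN\subset\ZZ^d$ and a measurable map $f:A^{\cN}\to A$ define the cellular automaton
$$F:A^{\ZZ^d}\to A^{\ZZ^d},\qquad F(x)_w=f\big((x_{w+u})_{u\in\cN}\big).$$
A \emph{vertex} of $\cN$ is an extreme point of its convex hull. We say that $F$ is \emph{permutive at} $v\in\cN$ if the map $x_v\mapsto f((x_u)_{u\in\cN})$ preserves $p$ for every choice of the other coordinates. In the main example, this means that the map is a permutation.

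An automaton which is permutive at a vertex preserves $\mu_0$ (Lemma~\ref{Lem:triangular}). When $F$ preserves $\mu_0$, its \emph{natural extension} $(X,\cB,\mu,T)$ is the time shift on the space of sequences $(x^t)_{t\in\ZZ}$ with $x^{t+1}=F(x^t)$, where each $x^t$ has law $\mu_0$. An automorphism is \emph{Bernoulli} if it is isomorphic to the shift of an i.i.d.\ process, of finite or infinite entropy.

\begin{theoremalph}\label{Thm:A}
Let $F$ be a cellular automaton on $A^{\ZZ^d}$ which is permutive at a nonzero vertex of its neighborhood. Then the natural extension of $(F,\mu_0)$ is Bernoulli.
\end{theoremalph}

The identity map shows that the vertex must be nonzero. Among the $256$ elementary automata ($A=\{0,1\}$, $\cN=\{-1,0,1\}$), the surjective ones are the identity, the complement, and the $28$ rules which are permutive at $-1$ or at $1$; see the list in \cite[notes to Chapter~6]{Wol02}. We thus obtain a complete dichotomy.

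\begin{Corollary}
A surjective elementary cellular automaton either satisfies $F^2={\rm Id}$ or has a Bernoulli natural extension. In particular, Rules $30$, $45$, $106$ and $154$ are Bernoulli.
\end{Corollary}

Permutivity can also be replaced by a dynamical assumption. Let $A$ be finite, $p$ uniform and $d=1$. Write $x\sim y$ if $x_i=y_i$ for all large $i$. In this case let $r(x,y)$ be the largest $i$ with $x_i\ne y_i$, with $r(x,x)=-\infty$. We say that $F$ \emph{expands to the right} if
$$\sup_{t\ge0}r(F^tx,F^ty)=+\infty\quad\text{whenever } x\sim y,\ x\ne y.$$
Expansion to the left is defined symmetrically. These properties are invariant under conjugacy by reversible automata. Positively expansive automata have both of them, and Rule~30 expands to the right.

\begin{theoremalph}\label{Thm:B}
A cellular automaton which expands to the right or to the left preserves the uniform measure, and its natural extension is Bernoulli.
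\end{theoremalph}

Since Ornstein and Weiss \cite{OrW73}, the Bernoulli property is usually proved by matching the conditional futures of different pasts at almost all times. For Rule~30, the randomness arriving from the left lets us match two futures during an interval of the form $[Cn,(C+1)n)$. Afterwards the differences stored on the right may come back, and we have no control over them. So we get a matching on a fixed proportion of times only. We will show that this is always enough.

Let $(X,\cB,\mu,T)$ be an automorphism of a standard probability space. We regard a finite partition as a measurable map $P:X\to\Lambda$ to a finite set. For $E\subset\ZZ$, put $P_E=(P\circ T^t)_{t\in E}$, and let $P^-=P_{(-\infty,0)}$. We denote laws and conditional laws by $\cL(\cdot)$ and $\cL(\cdot\,|\,\cdot)$. For two laws on $\Lambda^n$, the distance $\bar d$ is the least expected proportion of differing coordinates in a coupling.

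\begin{Definition}
The \emph{overlap} of a finite partition $P$ is
$$a(P)=1-\liminf_{n\to\infty}\ \EE\,\bar d\big(\cL(P_{[0,n)}\,|\,P^-),\ \cL(P_{[0,n)})\big).$$
A sequence $(Q_k)$ of finite partitions is \emph{exhausting} if the $\sigma$-algebras $\sigma(Q_k)$ increase to $\cB$ modulo $\mu$. We say that $T$ has \emph{positive overlap} if $\inf_k a(Q_k)>0$ for some exhausting sequence.
\end{Definition}

\begin{theoremalph}[Zero--one law]\label{Thm:C}
Let $T$ be weakly mixing and let $(Q_k)$ be exhausting. Then either $T$ is Bernoulli and $a(Q_k)=1$ for all $k$, or $a(Q_k)\to0$ as $k\to\infty$.
\end{theoremalph}

The closest earlier results that we know are Berbee's zero--one law for the weak Bernoulli coefficient \cite{Ber79,Bra05}, Katok's criterion for standardness in zero entropy \cite{Kat77}, and Rudolph's theorem that weakly mixing finite extensions of Bernoulli shifts are Bernoulli \cite{Rud78}. Our proof conditions on variables which carry little information, as in Thouvenot's notion of extremality \cite{Tho02}. It also uses Marton's sequential coupling \cite{Mar86} and Austin's decomposition theorem \cite{Aus18}. Appendix~\ref{Sec:appendix} shows that Theorems~\ref{Thm:A} and~\ref{Thm:B} can be obtained without Austin's theorem.

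The three main theorems follow from the three statements below. A finite partition of the natural extension of an automaton is \emph{local} if it depends on finitely many of the coordinates $x^t_w$.

\begin{Theorem}\label{Thm:gap}
Let $F$ be as in Theorem~\ref{Thm:A} or Theorem~\ref{Thm:B}. Then $F$ preserves $\mu_0$. After replacing $T$ by $T^{-1}$ if necessary, there is an integer $C\ge1$ such that for every local partition $P$ and all large $n$, the block $P_{[Cn,(C+1)n)}$ is independent of $P^-$.
\end{Theorem}

\begin{Theorem}\label{Thm:to-K}
A weakly mixing automorphism with positive overlap has the K-property.
\end{Theorem}

\begin{Theorem}\label{Thm:to-B}
A K-automorphism with positive overlap is Bernoulli.
\end{Theorem}

\section{Entropy and matchings}

All random variables take values in standard Borel spaces. We write $H$ for entropy, $I$ for mutual information, $D(\cdot\|\cdot)$ for relative entropy, and $\|\nu-\nu'\|=\sup_B|\nu(B)-\nu'(B)|$.

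\subsection{Basic estimates}

Given a finite partition $P$, let $H_n=H(P_{[0,n)})$ and $h=\lim H_n/n$. Then
$$e_n:=H_n-nh=I(P_{[0,n)};P^-)$$
satisfies $e_n\ge0$ and $e_n=o(n)$. If $Y$ has the law of $P_{[0,qn)}$, then $H(Y)\ge qnh$. Hence, for every random variable $Z$,
\begin{equation}\label{e.info}
qH_n-H(Y|Z)\le qe_n+I(Y;Z).
\end{equation}

For laws on $\Lambda^n$ it is convenient to use $W=n\bar d$, the least expected \emph{number} of differing coordinates. It is a jointly convex metric, and $W(\nu,\nu')\le n\|\nu-\nu'\|$. We fix Borel choices of optimal couplings. If $Y$ is a random word and $\pi$ is a law which may depend on $Z$, we put
$$W(Y|Z;\pi)=\EE\,W(\cL(Y|Z),\pi).$$

\begin{Lemma}\label{Lem:basic}
Let $\pi,\pi_1,\dots,\pi_q$ be laws on words of the appropriate lengths, depending only on $Z$.
\begin{enumerate}
\item[(i)] $W(Y|Z;\pi)\le W(Y|Z,Z';\pi)$.
\item[(ii)] If $Y$ is the concatenation of $Y_1,\dots,Y_q$ and $Y_{<j}=(Y_1,\dots,Y_{j-1})$, then
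$$W(Y|Z;\pi_1\otimes\cdots\otimes\pi_q)\le\sum_{j=1}^q W(Y_j|Z,Y_{<j};\pi_j).$$
\item[(iii)] For every $\eta>0$, one has $\EE\|\cL(Y|Z,Z')-\cL(Y|Z')\|\le\eta+I(Y;Z|Z')/\eta$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Item (i) follows from convexity. For (ii), fix $Z$ and draw pairs $(Y_j,\omega_j)$ successively, each from an optimal coupling of $\cL(Y_j|Z,Y_{<j})$ and $\pi_j$. Then $Y$ has law $\cL(Y|Z)$ and $(\omega_j)_j$ has the product law. In (iii), the inequalities of Pinsker and Jensen bound the left side by $\sqrt{I(Y;Z|Z')/2}$, which is at most the right side.
\end{proof}

\subsection{The K-property and very weak Bernoulli partitions}

By the theorem of Rokhlin and Sinai \cite{RoS61}, the K-property is equivalent to each of the following conditions:
\begin{itemize}
\item every nontrivial factor of $T$ has positive entropy;
\item for every finite partition $P$, the $\sigma$-algebra $\bigcap_n\sigma(P_{(-\infty,-n)})$ is trivial.
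\end{itemize}
A finite partition $P$ is \emph{very weak Bernoulli} if $W(P_{[0,n)}|P^-;\cL(P_{[0,n)}))=o(n)$.

\begin{Theorem}[Ornstein, Ornstein--Weiss \cite{Orn74,OrW74}]\label{Thm:Ornstein}
If an ergodic automorphism has an exhausting sequence of very weak Bernoulli partitions, then it is Bernoulli. Conversely, every finite partition of a Bernoulli automorphism is very weak Bernoulli.
\end{Theorem}

We can now deduce the main results from Theorems~\ref{Thm:gap}, \ref{Thm:to-K} and~\ref{Thm:to-B}.

\begin{proof}[Proof of Theorem~\ref{Thm:C}]
If $a(Q_k)$ does not tend to $0$, a subsequence of $(Q_k)$ shows that $T$ has positive overlap. By Theorems~\ref{Thm:to-K} and~\ref{Thm:to-B}, $T$ is Bernoulli. Then $a(Q_k)=1$ for all $k$ by Theorem~\ref{Thm:Ornstein}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{Thm:A} and~\ref{Thm:B}]
The inverse of a Bernoulli automorphism is Bernoulli, so we may assume that Theorem~\ref{Thm:gap} holds for $T$ itself. Take finite partitions $\xi_k$ of $A$ which increase to its $\sigma$-algebra. The local partitions $Q_k=(\xi_k(x^t_w))_{|t|,|w|\le k}$ form an exhausting sequence.

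By Theorem~\ref{Thm:gap}, $Q_k$ and $Q_k\circ T^t$ are independent for all large $t$, so $T$ is mixing. Moreover, for large $n$ the conditional and unconditional laws of a $Q_k$-name of length $(C+1)n$ have the same marginal on the last $n$ coordinates. They can be coupled so as to agree there, which gives $a(Q_k)\ge1/(C+1)$. Theorem~\ref{Thm:C} applies.
\end{proof}

\subsection{Decomposition into concentrated measures}

\begin{Theorem}[Austin {\cite[Theorem~C]{Aus18}}]\label{Thm:Austin}
For every $\varepsilon>0$ there are $c_0,\kappa>0$ such that, for every finite alphabet $\Sigma$, the following holds for all sufficiently large $k$. Let $\nu$ be a law on $\Sigma^k$ with one-dimensional marginals $\nu^{(i)}$, and put ${\rm TC}=\sum_iH(\nu^{(i)})-H(\nu)$. Then $\Sigma^k$ has a partition $B_1,\dots,B_s$ such that $s\le c_0\exp(c_0\,{\rm TC})$, $\nu(B_1)<\varepsilon$, and
$$\bar d\big(\nu',\nu(\cdot|B_l)\big)\le\frac1{\kappa k}D\big(\nu'\,\|\,\nu(\cdot|B_l)\big)+\varepsilon$$
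for every $l\ge2$ and every law $\nu'$ on $\Sigma^k$.
\end{Theorem}

\begin{Corollary}\label{Cor:labels}
Let $P$ be a finite partition and let $\eta,\delta>0$. There is $K>0$ such that, for arbitrarily large $n$, the word $U=P_{[0,n)}$ has a function $L=\phi(U)$ with the following properties. First, $H(L)\le\delta n$. Second, writing $\nu_l=\cL(U|L=l)$, one has
$$W(U|L,Z;\nu_L)\le\eta n+K\,I(U;Z|L)$$
for every random variable $Z$ coupled with $U$.
\end{Corollary}

\begin{proof}
Take $c_0,\kappa$ from Theorem~\ref{Thm:Austin} with $\varepsilon=\eta/2$, and choose $b$ with $c_0e_b\le\delta b/2$. For $n=bk$, regard $U$ as a word of length $k$ over $\Sigma=\Lambda^b$. Then ${\rm TC}=kH_b-H_{bk}\le ke_b$. Let $L$ be the index of the set $B_l$ containing $U$. For large $k$,
$$H(L)\le\log c_0+c_0ke_b\le\delta n.$$
The proportion of differing symbols of two words is at most the proportion of differing $b$-blocks. Hence $W(\nu',\nu_l)\le(b/\kappa)D(\nu'\|\nu_l)+\eta n/2$ for $l\ge2$. For $l=1$ we use $W\le n$. Now take $\nu'=\cL(U|L,Z)$ and integrate. Since $\EE\,D(\cL(U|L,Z)\|\nu_L)=I(U;Z|L)$, we may take $K=b/\kappa$.
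\end{proof}

\section{Proof of Theorem~\ref{Thm:gap}: independence after a linear gap}

Replacing $P$ by $P\circ T^k$ does not change the law of the process. We may therefore assume that a given local partition is a function of finitely many coordinates of $x^0$.

\subsection{Permutive automata}

Assume that $F$ is permutive at a vertex $v$. The linear forms $\ell:\RR^d\to\RR$ with $\ell(v)>\ell(u)$ for all $u\in\cN\setminus\{v\}$ form a nonempty open set. Choose one which is injective on $\ZZ^d$. Let $\cN_t$ be the set of sums of $t$ elements of $\cN$, with $\cN_0=\{0\}$. The next lemma is the triangular structure used in \cite{Wil75,She92}.

\begin{Lemma}\label{Lem:triangular}
Let $x$ have law $\mu_0$, let $t\ge1$, and let $B\subset\ZZ^d$ be finite and nonempty. Then $F^t(x)|_B$ has law $p^{\otimes B}$ and is independent of $\{x_z:\ \ell(z)<\min_B\ell+t\ell(v)\}$. In particular, $F$ preserves $\mu_0$.
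\end{Lemma}

\begin{proof}
The variable $F^t(x)_w$ depends only on the coordinates in $w+\cN_t$, and $\ell$ attains its maximum on this set only at $w+tv$. Among the arguments $F^{t-1}(x)_{w+u}$ of $f$, only the one with $u=v$ depends on $x_{w+tv}$. By induction on $t$, the map $x_{w+tv}\mapsto F^t(x)_w$ preserves $p$ when the other coordinates are fixed.

Thus $F^t(x)_w$ has law $p$ and is independent of $\{x_z:\ell(z)<\ell(w+tv)\}$. These coordinates determine $F^t(x)_{w'}$ whenever $\ell(w')<\ell(w)$. The lemma follows by listing $B$ in increasing order of $\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:gap} for permutive automata]
Since $v\ne0$, we have $\ell(v)\neq0$. Let $R=\max_{\cN}|\ell|$, and choose an integer $C$ with $C|\ell(v)|\ge R+1$. Let $P$ be a function of $x^0|_E$ with $E$ finite and nonempty, put $b=\max_E|\ell|$, and let $n>2b$. The block $P_{[t,t+n)}$ is a function of $x^t|_B$, where
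$$B=\bigcup_{0\le j<n}(E+\cN_j),\qquad \min_B\ell\ge-b-Rn.$$

Suppose first that $\ell(v)>0$. For $s\ge1$, the block $P_{[-s,0)}$ depends only on the coordinates $x^{-s}_z$ with $\ell(z)\le b+s\ell(v)$. On the other hand,
$$\min_B\ell+(s+Cn)\ell(v)\ge-b+n+s\ell(v)>b+s\ell(v).$$
Lemma~\ref{Lem:triangular}, with $x=x^{-s}$ and $t=s+Cn$, shows that $x^{Cn}|_B$ is independent of $P_{[-s,0)}$. Letting $s\to\infty$ gives the conclusion for $T$.

Suppose now that $\ell(v)<0$. For $t\ge(C+1)n$, the variable $P\circ T^t$ depends only on the coordinates $x^0_z$ with
$$\ell(z)\le b+t\ell(v)\le b-(R+1)n<-b-Rn.$$
These sites lie outside $B$. Hence $P_{[0,n)}$ is independent of $P_{[(C+1)n,\infty)}$. By stationarity, this is the conclusion for $T^{-1}$.
\end{proof}

\subsection{Expanding automata}

By symmetry, we may assume that $F$ expands to the right. Choose $R\ge1$ with $\cN\subset[-R,R]$, so that $r(Fx,Fy)\le r(x,y)+R$ for $x\sim y$.

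\begin{Lemma}\label{Lem:speed}
There is an integer $M\ge1$ such that for all distinct $x\sim y$ and all $t\ge0$,
$$r(F^tx,F^ty)\ge r(x,y)+t/M-RM.$$
\end{Lemma}

\begin{proof}
The pairs with $r(x,y)=0$ form a compact set. For each of them there is $t\ge1$ such that $F^tx$ and $F^ty$ differ at a positive site, and this condition is open. So such a time can be chosen at most some constant $M$.

By translation invariance, for any distinct $x\sim y$ there are times $0=t_0<t_1<\cdots$ with $t_{j+1}-t_j\le M$ and $r(F^{t_j}x,F^{t_j}y)\ge r(x,y)+j$. Take the first $t_j\ge t$. Then $j\ge t/M$, and $r$ increases by at most $RM$ between the times $t$ and $t_j$.
\end{proof}

The map $F$ is injective on each $\sim$-class; that is, it is \emph{left-closing}. In particular, it does not identify distinct configurations which differ at finitely many sites. It is therefore surjective, has finite fibers, and preserves $\mu_0$ \cite{Hed69}.

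We use the following property of left-closing automata \cite[Proposition~5.44]{Kur03}, in the form stated in \cite{KSW18}. For all large $m$, for every configuration $x$ and every $b\in A$, there is a configuration $x'$ such that
\begin{equation}\label{e.closing}
x'|_{(m,2m]}=x|_{(m,2m]},\qquad F(x')|_{(0,2m]}=F(x)|_{(0,2m]},\qquad F(x')_0=b.
\end{equation}

\begin{Lemma}\label{Lem:classes}
The map $F$ sends the $\sim$-class of $x$ bijectively onto the $\sim$-class of $Fx$.
\end{Lemma}

\begin{proof}
Only surjectivity remains to be proved. Fix $m>2R$ as in \eqref{e.closing}, and let $z\sim Fx$. After a translation, $z_i=F(x)_i$ for $i>0$. Put $y_i=x_i$ for $i>m$, and consider the statement
\begin{itemize}
\item[$(*_j)$] some configuration agrees with $y$ on $(j+m,j+2m]$, and its image agrees with $z$ on $(j,j+2m]$.
\end{itemize}
For $j\ge0$, the configuration $x$ proves $(*_j)$. If $j\le0$ and $(*_j)$ holds, the translate of \eqref{e.closing} with $b=z_j$ provides a symbol $y_{j+m}$ for which $(*_{j-1})$ holds. This defines a configuration $y\sim x$ satisfying $(*_j)$ for all $j\in\ZZ$. Since $m>2R$, the statement $(*_j)$ gives $F(y)_i=z_i$ at $i=j+m+R+1$. Thus $Fy=z$.
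\end{proof}

Identify $A$ with a cyclic group. Fix $t\ge1$ and a finitely supported $u\in A^{\ZZ}$. By Lemma~\ref{Lem:classes}, there is a unique configuration $\tau_u(x)\sim x$ with
$$F^t(\tau_u(x))=F^t(x)+u.$$

\begin{Lemma}\label{Lem:holonomy}
The map $\tau_u$ preserves $\mu_0$.
\end{Lemma}

\begin{proof}
The map $\tau_u$ has a Borel graph, so it is Borel. Its inverse is $\tau_{-u}$, and it sends the fiber $F^{-t}(z)$ onto $F^{-t}(z+u)$. Let $\mu'$ be the law of a uniformly chosen point of $F^{-t}(z)$, where $z$ has law $\mu_0$. Since $z\mapsto z+u$ preserves $\mu_0$, the map $\tau_u$ preserves $\mu'$.

The measure $\mu'$ is invariant under the spatial shift and has $\mu_0$ as a factor. Its entropy for the shift is thus at least $\log|A|$, which forces $\mu'=\mu_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:gap} for expanding automata]
Put $C=M(R+1)$. Let $P$ be a function of $x^0|_{[-b,b]}$, and let $n>2b+RM$. The block $P_{[Cn,(C+1)n)}$ is a function of $x^{Cn}|_B$, where $B=[-b-Rn,b+Rn]$.

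Fix $s\ge1$, and take $x=x^{-s}$ and $t=s+Cn$. Let $u\ne0$ be supported in $B$, and put $y=\tau_u(x)$. By Lemma~\ref{Lem:speed}, for $0\le j<s$,
$$r(F^jx,F^jy)\le r(F^tx,F^ty)-Cn/M+RM\le b-n+RM<-b.$$
So $\tau_u$ leaves $P_{[-s,0)}$ unchanged and adds $u$ to $x^{Cn}|_B$. By Lemma~\ref{Lem:holonomy}, the conditional law of $x^{Cn}|_B$ given $P_{[-s,0)}$ is invariant under all translations of $A^B$. It is therefore uniform. Letting $s\to\infty$ completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{Thm:to-K}: the K-property}

In this section and the next, $T$ has positive overlap. Fix an exhausting sequence $(Q_k)$ and a number $c>0$ with $a(Q_k)>c$ for all $k$. Put
$$\theta=c^2/8.$$
It is essential that $\theta$ does not depend on the partition considered.

\subsection{Matching independently chosen pieces}

\begin{Proposition}\label{Pro:independent}
For every finite partition $P$ there is $\delta>0$ such that the following holds for all large $n$. Let $L$ be a finite-valued measurable function on $X$ with $H(L)\le\delta n$, let $\nu_l=\cL(P_{[0,n)}|L=l)$, and let $L'$ be an independent copy of $L$. Then
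$$\EE\,W(\nu_L,\nu_{L'})\le(1-\theta)n.$$
\end{Proposition}

\begin{proof}
Choose $Q=Q_k$ and a map $\psi$ with $\mu(P\ne\psi\circ Q)\le c^2/16$. Since $a(Q)>c$, there is $m$ such that
$$W(Q_{[0,m)}|Q^-;\rho)\le(1-c)m,\qquad\text{where }\rho=\cL(Q_{[0,m)}).$$
Put $\eta=c/6$ and $\delta=\eta^2/m$, and let $n\ge m/\eta$. Cut $Q_{[0,n)}$ into blocks $V_1,\dots,V_q$ of length $m$ and a remainder of length less than $m$. By stationarity and Lemma~\ref{Lem:basic}(i),(iii),
$$W(V_j|L,V_{<j};\rho)\le(1-c+\eta)m+\frac m\eta I(V_j;L|V_{<j}).$$
The mutual informations on the right add up to at most $H(L)$. Let $\pi$ be the product of $\rho^{\otimes q}$ with any fixed law on the remainder. Lemma~\ref{Lem:basic}(ii) gives
$$W(Q_{[0,n)}|L;\pi)\le(1-c+\eta)n+\frac m\eta\delta n+m\le(1-c/2)n.$$

Hence we can couple a point $x$ of law $\mu$ with a word $\omega$ of law $\pi$ so that $\omega$ is independent of $L(x)$ and
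$$\frac1n\sum_{t=0}^{n-1}\PP\big(Q(T^tx)=\omega_t\big)\ge\frac c2.$$
Let $x'$ be a conditionally independent copy of $x$ given $\omega$. Then $L(x')$ is independent of $(x,\omega)$, and $L(x)$ is independent of $(x',\omega)$. Consequently $L(x)$ and $L(x')$ are independent. Moreover, given that they equal $l$ and $l'$, the $P$-names of $x$ and $x'$ form a coupling of $\nu_l$ and $\nu_{l'}$.

By the Cauchy--Schwarz inequality,
$$\frac1n\sum_{t=0}^{n-1}\PP\big(Q(T^tx)=Q(T^tx')\big)\ge\frac1n\sum_{t=0}^{n-1}\EE\Big[\PP\big(Q(T^tx)=\omega_t\,\big|\,\omega\big)^2\Big]\ge\frac{c^2}4.$$
By the choice of $\psi$, the expected proportion of times at which the two $P$-names agree is at least $c^2/4-2c^2/16=\theta$.
\end{proof}

\subsection{Proof of Theorem~\ref{Thm:to-K}}

Suppose that $T$ is weakly mixing and has a nontrivial factor of zero entropy. This factor is weakly mixing, so it has no atoms. It therefore contains a finite partition $P$ all of whose elements have measure less than $\theta$.

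Take $L=P_{[0,n)}$. Since $H(L)=o(n)$, Proposition~\ref{Pro:independent} applies for large $n$. But $\nu_l$ is the Dirac mass at the word $l$, so
$$\EE\,W(\nu_L,\nu_{L'})=n\Big(1-\sum_{i\in\Lambda}\mu(P=i)^2\Big)>(1-\theta)n.$$
This contradiction proves the K-property.\qed

\section{Proof of Theorem~\ref{Thm:to-B}: the Bernoulli property}

We would like to match two names partly, and then to repeat the operation on the blocks where they differ. The conditional laws of these remaining blocks are not chosen independently, so Proposition~\ref{Pro:independent} does not apply to them. We first use the K-property to remove the independence assumption.

\subsection{Admissible constants}

Let $P$ be a finite partition. An \emph{$N$-pair} for $P$ is a triple of random variables $(Y,Y',Z)$ such that $Y$ and $Y'$ both have the law of $P_{[0,N)}$. Its \emph{cost} and its \emph{distance} are
$$J=I(Y;Z)+I(Y';Z),\qquad \Delta=W\big(\cL(Y|Z),\cL(Y'|Z)\big).$$
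Thus $J$ is a number and $\Delta$ is a function of $Z$. Both depend only on the laws of $(Y,Z)$ and $(Y',Z)$.

\begin{Definition}
A number $\alpha\in[0,1]$ is \emph{admissible} for $P$ if for every $\eta>0$ there is $K>0$ such that, for all large $N$, every $N$-pair satisfies
\begin{equation}\label{e.admissible}
\EE\,(\Delta-\alpha N)_+\le\eta N+KJ.
\end{equation}
\end{Definition}

The number $1$ is admissible. Deleting the last $k$ symbols of $Y$ and $Y'$ does not increase $J$, and it decreases $\Delta$ by at most $k$. It is therefore enough to prove \eqref{e.admissible} when $N$ is a large multiple of some integer, which may depend on $\eta$.

\subsection{Matching arbitrary pieces}

\begin{Proposition}\label{Pro:uniform}
If $T$ has the K-property, then $1-\theta$ is admissible for every finite partition $P$.
\end{Proposition}

\begin{proof}
Fix $\eta>0$. Take $\delta$ from Proposition~\ref{Pro:independent}. Then take $K$, $n$, $L=\phi(P_{[0,n)})$ and $(\nu_l)$ from Corollary~\ref{Cor:labels}, with $n$ so large that Proposition~\ref{Pro:independent} applies and $Ke_n\le\eta n$. Let $\lambda$ be the law of $L$. Since $P$ has a trivial tail, there is an integer $g\ge1$ with
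\begin{equation}\label{e.tail}
I\big(L;P_{(-\infty,-(g-1)n)}\big)\le\eta^2.
\end{equation}

Let $(Y,Y',Z)$ be an $N$-pair with $N=qn$. Cut $Y$ into blocks $U_1,\dots,U_q$ of length $n$. Define the labels $L_j=\phi(U_j)$, put ${\bf L}=(L_1,\dots,L_q)$, and let
$$\lambda_j=\cL(L_j|Z),\qquad\widehat\nu=\EE\big[\nu_{L_1}\otimes\cdots\otimes\nu_{L_q}\,\big|\,Z\big].$$
Define $\lambda_j'$ and $\widehat\nu'$ from $Y'$ in the same way.

\smallskip
\noindent\emph{Step 1: given the labels, the blocks are almost independent.}
By the chain rule, the inequality $H({\bf L}|Z)\le qH(L)$, and \eqref{e.info},
\begin{align*}
\sum_{j=1}^qI\big(U_j;(Z,{\bf L},U_{<j})\,\big|\,L_j\big)
&=q\big(H_n-H(L)\big)-\big(H(Y|Z)-H({\bf L}|Z)\big)\\
&\le qe_n+I(Y;Z).
\end{align*}
The joint convexity of $W$, Lemma~\ref{Lem:basic}(ii) and Corollary~\ref{Cor:labels} now give
\begin{equation}\label{e.step1}
\EE\,W(\cL(Y|Z),\widehat\nu)\le\sum_{j=1}^qW(U_j|Z,{\bf L},U_{<j};\nu_{L_j})\le2\eta N+K\,I(Y;Z).
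\end{equation}

\smallskip
\noindent\emph{Step 2: most labels have almost the law $\lambda$.}
Let ${\bf L}_j^-=(L_{j-g},L_{j-2g},\dots)$, where only positive indices are kept. By \eqref{e.tail} and stationarity,
$$I(L_j;Z)\le I(L_j;{\bf L}_j^-)+I(L_j;Z|{\bf L}_j^-)\le\eta^2+I(L_j;Z|{\bf L}_j^-).$$
On each residue class modulo $g$, the last terms add up to at most $I(Y;Z)$. By Lemma~\ref{Lem:basic}(iii),
\begin{equation}\label{e.step2}
\sum_{j=1}^q\EE\|\lambda_j-\lambda\|\le2\eta q+\frac g\eta I(Y;Z).
\end{equation}

\smallskip
\noindent\emph{Step 3: the matching.}
Given $Z$, draw the label sequences of $Y$ and $Y'$ independently. Then couple the corresponding laws $\nu_l$ and $\nu_{l'}$ optimally, independently in each block. This is a coupling of $\widehat\nu$ and $\widehat\nu'$. Since $0\le W(\nu_l,\nu_{l'})\le n$, Proposition~\ref{Pro:independent} yields
\begin{align*}
W(\widehat\nu,\widehat\nu')&\le\sum_{j=1}^q\sum_{l,l'}\lambda_j(l)\lambda_j'(l')W(\nu_l,\nu_{l'})\\
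&\le(1-\theta)N+n\sum_{j=1}^q\big(\|\lambda_j-\lambda\|+\|\lambda_j'-\lambda\|\big).
\end{align*}
Combining this with \eqref{e.step1}, \eqref{e.step2} and their versions for $Y'$, we obtain
$$\EE\big(\Delta-(1-\theta)N\big)_+\le8\eta N+(K+ng/\eta)J.$$
As $\eta$ is arbitrary, $1-\theta$ is admissible.
\end{proof}

\subsection{Improving a matching}

The next proposition holds for every automorphism. We regard $P_{(-m,m)}$ as a finite partition with values in $\Lambda^{2m-1}$.

\begin{Proposition}\label{Pro:improve}
Suppose that $\alpha$ is admissible for $P$, and that $\beta$ is admissible for $P_{(-m,m)}$ for every $m\ge1$. Then $\alpha\beta$ is admissible for $P$.
\end{Proposition}

\begin{proof}
Fix $\eta>0$, and let $K$ be the constant in \eqref{e.admissible} for $P$ and $\alpha$. Choose $m$ so large that \eqref{e.admissible} holds for all $m$-pairs and
\begin{equation}\label{e.choice-m}
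K(e_m+\log2)\le\eta m.
\end{equation}
Put $P^*=P_{(-m,m)}$, and let $K^*$ be the constant in \eqref{e.admissible} for $P^*$ and $\beta$. Let $(Y,Y',Z)$ be an $N$-pair for $P$, with $N=qm$ large. Cut $Y$ and $Y'$ into blocks $U_j$ and $U_j'$ of length $m$.

\smallskip
\noindent\emph{Step 1: the first matching.}
Extend $Y$ to a $P^*$-name $Y^*$, using the conditional law of $P^*_{[0,N)}$ given $P_{[0,N)}=Y$ and independent randomness. Then $I(Y^*;Z)=I(Y;Z)$. Extend $Y'$ in the same way. This gives an $N$-pair for $P^*$ with cost $J$, whose distance $\Delta^*$ satisfies
\begin{equation}\label{e.first}
\EE(\Delta^*-\beta N)_+\le\eta N+K^*J.
\end{equation}
Given $Z$, couple the two extended names optimally. This also couples $Y$ and $Y'$. Let
$$S=\{1\le j\le q:\ U_j=U_j'\}.$$
If $j\notin S$, the extended names differ at all $m$ times of the $j$-th block. Hence
\begin{equation}\label{e.S}
m\,\EE\big[q-|S|\,\big|\,Z\big]\le\Delta^*.
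\end{equation}

\smallskip
\noindent\emph{Step 2: the second matching.}
Let $V_j=U_j$ for $j\in S$ and $V_j=*$ otherwise, where $*$ is a new symbol. Put $V=(V_1,\dots,V_q)$ and $Z^\circ=(Z,S,V)$. We keep the laws of $(Y,Z^\circ)$ and $(Y',Z^\circ)$, and we couple $Y$ and $Y'$ again, one block at a time. Given
$$Z_j=(Z^\circ,U_{<j},U'_{<j}),$$
we draw $(U_j,U_j')$ from an optimal coupling of $\cL(U_j|Z^\circ,U_{<j})$ and $\cL(U_j'|Z^\circ,U'_{<j})$. Let $w_j$ be the $W$-distance between these two laws.

From now on we use this new coupling, and $S$ is the set recorded in $Z^\circ$. For $j\in S$ both laws are the Dirac mass at $V_j$, so $w_j=0$. By \eqref{e.S},
\begin{equation}\label{e.second}
\Delta\le\sum_{j=1}^q\EE[w_j|Z]\le\alpha\Delta^*+\sum_{j=1}^q\EE\big[(w_j-\alpha m)_+\,\big|\,Z\big].
\end{equation}

\smallskip
\noindent\emph{Step 3: the cost of the unmatched blocks.}
Let $\widetilde Z_j=Z_j$ if $j\notin S$, and $\widetilde Z_j=*$ if $j\in S$. Then $(U_j,U_j',\widetilde Z_j)$ is an $m$-pair for $P$, and its distance equals $w_j$ on the event $\{j\notin S\}$. Since $w_j=0$ outside this event,
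\begin{equation}\label{e.third}
\EE(w_j-\alpha m)_+\le\eta m+K\big(I(U_j;\widetilde Z_j)+I(U_j';\widetilde Z_j)\big).
\end{equation}
Let $\chi_j$ be the indicator of $\{j\in S\}$. By construction $\cL(U_j|Z_j)=\cL(U_j|Z^\circ,U_{<j})$, and this law has zero entropy when $j\in S$. Splitting according to $\chi_j$, we find
$$H(U_j|\widetilde Z_j)=H(V_j|\chi_j)+H(U_j|Z^\circ,U_{<j}).$$
We sum over $j$. By subadditivity and the chain rule,
$$\sum_{j=1}^qH(U_j|\widetilde Z_j)\ge H(V|Z,S)+H(Y|Z,S,V)\ge H(Y|Z,S)\ge H(Y|Z)-q\log2.$$
Together with \eqref{e.info}, this gives
\begin{equation}\label{e.fourth}
\sum_{j=1}^qI(U_j;\widetilde Z_j)\le q(e_m+\log2)+I(Y;Z).
\end{equation}
The same estimate holds for $Y'$, because $V_j=U_j'$ for $j\in S$.

\smallskip
By \eqref{e.choice-m}, \eqref{e.third} and \eqref{e.fourth}, we have $\sum_j\EE(w_j-\alpha m)_+\le3\eta N+KJ$. Then \eqref{e.first} and \eqref{e.second} imply
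$$\EE(\Delta-\alpha\beta N)_+\le4\eta N+(K+K^*)J.$$
As $\eta$ is arbitrary, $\alpha\beta$ is admissible.
\end{proof}

\begin{Corollary}\label{Cor:VWB}
If some $\beta<1$ is admissible for $P_{(-m,m)}$ for every $m\ge1$, then $P$ is very weak Bernoulli.
\end{Corollary}

\begin{proof}
By Proposition~\ref{Pro:improve} and induction, $\beta^k$ is admissible for $P$ for every $k$. Take $Y=P_{[0,N)}$ and $Z=P^-$, and let $Y'$ be a copy of $Y$ independent of $Z$. This $N$-pair has cost $e_N=o(N)$. Thus \eqref{e.admissible} gives
$$\limsup_{N\to\infty}\frac1N\,W\big(P_{[0,N)}|P^-;\cL(P_{[0,N)})\big)\le\beta^k+\eta$$
for all $k\ge1$ and $\eta>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:to-B}]
By Proposition~\ref{Pro:uniform}, Corollary~\ref{Cor:VWB} applies to every finite partition with $\beta=1-\theta$. So every finite partition is very weak Bernoulli, and $T$ is Bernoulli by Theorem~\ref{Thm:Ornstein}.
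\end{proof}

\appendix

\section{A direct matching for cellular automata}\label{Sec:appendix}

For the automata of Theorems~\ref{Thm:A} and~\ref{Thm:B}, the times at which the names are matched can be fixed in advance. This gives an elementary substitute for Proposition~\ref{Pro:uniform}.

\begin{Proposition}
Let $T$ and $C$ be as in Theorem~\ref{Thm:gap}. Then $\beta=C/(C+1)$ is admissible for every local partition $P$.
\end{Proposition}

\begin{proof}
Fix $n$ for which the conclusion of Theorem~\ref{Thm:gap} holds, and let $\rho=\cL(P_{[0,n)})$. Let $(Y,Y',Z)$ be an $N$-pair with $N=q(C+1)n$. Cut $Y$ into $q$ blocks of equal length, and let $V_j$ consist of the last $n$ symbols of the $j$-th block. Then $V=(V_1,\dots,V_q)$ has law $\rho^{\otimes q}$. By Lemma~\ref{Lem:basic}(ii),(iii), for every $\eta>0$,
$$W(V|Z;\rho^{\otimes q})\le\sum_{j=1}^qn\Big(\eta+\frac1\eta I(V_j;Z|V_{<j})\Big)\le\eta N+\frac n\eta I(Y;Z).$$
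The same holds for the word $V'$ obtained from $Y'$. There are $\beta N$ other coordinates, so $\Delta\le\beta N+W(\cL(V|Z),\cL(V'|Z))$. Hence $\EE(\Delta-\beta N)_+\le2\eta N+(n/\eta)J$.
\end{proof}

If $P$ is local, then so is $P_{(-m,m)}$. By Corollary~\ref{Cor:VWB}, all local partitions are very weak Bernoulli. Theorem~\ref{Thm:Ornstein} then gives Theorems~\ref{Thm:A} and~\ref{Thm:B} without any use of Theorem~\ref{Thm:Austin}.

\end{document}
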